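\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{as}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bD}{\mathbf D}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}

\title[The critical decay rate for generalized Fourier transforms]{The critical decay rate for generalized Fourier transforms in long-range $N$-body problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the decay rate $|x|^{-\mu}$ of the potentials at which $N$-body scattering ceases to be described by square integrable amplitudes. The critical exponent is $\mu_*=(\sqrt{41}-5)/4=0.3507\ldots$. For $\mu>\mu_*$ we construct complete generalized Fourier transforms, which diagonalize the Hamiltonian and the asymptotic velocity, and unitary scattering matrices. In particular asymptotic absolute continuity holds, a property previously known for $\mu>1/2$. For every $\mu<\mu_*$ and every dimension $d\geq2$ we construct a three-body system with smooth pair potentials which has a channel whose asymptotic velocities all lie in a hyperplane. After an arbitrarily small compactly supported perturbation, this channel is reached from an ordinary incoming channel.
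\end{abstract}

\maketitle

\section{Introduction}\label{s1}
A scattering experiment measures the distribution of the final velocities of the fragments. Generalized Fourier transforms and scattering matrices describe this distribution by square integrable amplitudes on spheres, so they presuppose that it has a density. We find the decay rate of the potentials down to which all scattering states of an $N$-body system have such a description. Below this rate the density may fail to exist.

We begin with two-body problems, where there is no such restriction. If $\partial^\gamma V(x)=O(|x|^{-\mu-|\gamma|})$ on $\R^n$ for some $\mu>0$, the behavior at infinity of $(-\Delta+V-\lambda\mp i0)^{-1}f$ defines amplitudes in $L^2(\mathbb S^{n-1})$. They give unitary spectral representations of the continuous part of $-\Delta+V$, which are equivalent to those obtained from the wave operators (see Ikebe--Isozaki \cite{II} and G\^atel--Yafaev \cite{GY}). The final velocity therefore has a density however small $\mu$ is. Concentration on special directions is known for potentials which do not decay (see Herbst \cite{He}).

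To pass to $N$-body problems, let $X$ be a Euclidean space and $\{X_a\}_{a\in\mathcal A}$ a finite family of subspaces, stable under intersection and containing $X_{a_{\min}}=X$ and $X_{a_{\max}}=\{0\}$. We write $b\leq a$ for $X_b\supset X_a$. We put $X^a:=X_a^\perp$, and denote the components of $x$ in $X_a$ and $X^a$ by $x_a=\Pi_ax$ and $x^a$. The same convention applies to $\nabla$, $D:=-i\nabla$ and $\Delta$. The Hamiltonians of the system and of its subsystems are
$$H:=-\Delta+\sum_{b\neq a_{\min}}V_b(x^b),\qquad H^a:=-\Delta^a+\sum_{a_{\min}\neq b\leq a}V_b(x^b),$$
where $V_b$ decays like $|x^b|^{-\mu}$. The sets $Z_a:=X_a\setminus\bigcup_{b\nleq a}X_b$ form a partition of $X$. We let $C_a$ be the unit sphere of $X_a$ and $n_a:=\dim X_a$. A channel $\alpha$ consists of an index $a\neq a_{\max}$ and a normalized eigenfunction $u_\alpha$ of $H^a$ with eigenvalue $E_\alpha$.

For non-threshold channels, Vasy \cite{Va} showed in the short-range case that the scattering matrices can be read off from generalized eigenfunctions. Ashida \cite{As} extended this to $\mu>1/2$, and identified the stationary generalized Fourier transforms, with values in $L^2(C_a)$, with the time-dependent ones. Skibsted \cite{Sk} treated arbitrary channels for $\mu>\sqrt3-1$, and channels with decaying eigenfunctions for $\mu>0$.

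These transforms account for all scattering states when $\mu>\sqrt3-1$, by Derezi\'nski's theorem on asymptotic completeness \cite{De2}. For $\mu<1/2$ they need not, since Yafaev \cite{Ya2} found states which belong to no channel. On the other hand, the asymptotic velocities $P^\pm=\lim_{t\to\pm\infty}x(t)/t$ exist for all $\mu>0$ \cite{De1,De2}. One can thus ask whether the space of amplitudes can be enlarged so that the transforms become complete. A necessary condition is \emph{asymptotic absolute continuity}: on each $Z_a$ the spectral measure of $P^\pm$ is absolutely continuous with respect to the Lebesgue measure of $X_a$. This property is closely related to the asymptotic clustering of Sigal--Soffer \cite{SS}. To our knowledge, the weakest general condition under which it has been proved is $\mu>1/2$ (see \cite{De1} and \cite[Chapter 6]{DG}), and no counterexample was known for any $\mu>0$.

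We show that the answer changes at
$$\mu_*:=\frac{\sqrt{41}-5}{4},\qquad\text{the positive root of}\quad\frac2{2+\mu}-\mu=\frac12 .$$
For $\mu>\mu_*$ we construct complete transforms for every $N$, with no assumption on the eigenfunctions of the subsystems. For every $\mu<\mu_*$ asymptotic absolute continuity fails for a three-body system. We do not decide the case $\mu=\mu_*$.

The exponent has the following heuristic explanation. By \cite{De2}, a cluster has size at most about $t^{2/(2+\mu)}$. The dipole force on it displaces its center of mass by at most about $t^{2/(2+\mu)-\mu}$, and a free wave packet spreads at least like $t^{1/2}$. If the spreading is larger, the internal motion cannot steer the center of mass. In the opposite case we make it do so. We build a pair potential from a chain of wells, along which a very weak field moves the pair outward by tunneling. The energy of this state is a convex function of the field, so an inhomogeneous field focuses the beam, much as in the guiding of low-field-seeking atoms. The idea of driving a pair adiabatically by the field of a third particle is due to Yafaev \cite{Ya2}.

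The paper is arranged in the following way. Section \ref{s2} contains the main results. In section \ref{s3} we estimate the size of clusters, and in section \ref{s4} we separate the intercluster motion. The chain of wells is constructed in section \ref{s5}, and approximate eigenfunctions for the motion transverse to the beam in section \ref{s6}. We prove completeness in section \ref{s7} and the existence of singular channels in section \ref{s8}.

\section{Preliminaries and the main results}\label{s2}
We use the class of potentials of \cite{As}, but with an arbitrary exponent.

\begin{as}\label{A}
For some $\mu>0$, each $V_b$ is a sum $V_b^s+V_b^l$ of real functions such that
\begin{itemize}
\item[(1)] $V_b^s$ has compact support and $V_b^s(1-\Delta^b)^{-1}$ is compact;
\item[(2)] $V_b^l$ is smooth and $|\partial^\gamma V_b^l(x^b)|\leq C_\gamma\langle x^b\rangle^{-\mu-|\gamma|}$ for all $\gamma$.
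\end{itemize}
\end{as}

The sets $\mathcal T_a:=\bigcup_{b\leq a}\sigma_{pp}(H^b)$ are closed and countable \cite{PSS}.

\begin{lem}[{\cite{De1,De2}, \cite[Chapter 6]{DG}}]\label{vel}
There are vectors $P^\pm$ of commuting self-adjoint operators, commuting with $H$, such that for continuous $\varphi$ vanishing at infinity
$$\varphi(P^\pm)=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}\varphi(x/t)e^{-itH}.$$
We have $\Ran1_{\{0\}}(P^\pm)=\mathcal H_{pp}(H)$. On $\Ran1_{Z_a}(P^\pm)$ the spectrum of $H-|P^\pm|^2/4$ is contained in $\mathcal T_a$.
\end{lem}

Let $\chi_0\in C^\infty(\R)$ be real, equal to $0$ on $(-\infty,1]$ and equal to $1$ on $[2,\infty)$. Suppose $\mu>\mu_*$, and fix $a\neq a_{\max}$ and $\nu$ with $\mu_*<\nu<\min\{\mu,1/2\}$. For large $T$ we set
$$W(t,x):=\chi_0(t/T)\sum_{b\nleq a}V_b^l(x^b)\chi_0(|x^b|t^{-1}\log t).$$
With constants independent of $T$,
\begin{equation}\label{Wb}
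|\partial_x^\gamma W(t,x)|\leq C_\gamma t^{-\nu-|\gamma|}.
\end{equation}
We shall see in Lemma \ref{cl} that for $\xi\in X_a$ the problem
\begin{equation}\label{ham}
\dot q=2p,\quad\dot p=-\nabla_aW(t,q),\quad q(0)=0,\quad p(+\infty)=\xi
\end{equation}
has a unique solution in $X_a\times X_a$, and that $\xi\mapsto q(t,\xi)$ has a smooth inverse $\xi(t,\cdot)$ for $t>0$. We define the action by $S(t,q(t,\xi)):=\int_0^t(|p|^2-W(t',q))dt'$. We then define a unitary map from $L^2(X_a;L^2(X^a))$ to $L^2(X)$ by
$$(M(t)f)(x):=e^{iS(t,x_a)}|\det\partial_{x_a}\xi(t,x_a)|^{1/2}f(\xi(t,x_a),x^a).$$
Modifiers of this form go back to Yafaev \cite{Ya1}. Let $\mathcal U(t,\xi)$ be the propagator on $L^2(X^a)$ of
$$H^a+W(t,q(t,\xi)+x^a)-W(t,q(t,\xi)),$$
with $\mathcal U(0,\xi)=1$, and let $\mathcal U(t)$ be its direct integral over $\xi$. The internal states with momentum $\xi$ form the closed subspace
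$$\mathfrak h_a^+(\xi):=\{\phi\in L^2(X^a):\lim_{t\to\infty}\|1_{\{|x^a|>\epsilon t\}}\mathcal U(t,\xi)\phi\|=0\text{ for all }\epsilon>0\}.$$

\begin{thm}\label{main1}
Suppose Assumption \ref{A} with $\mu>\mu_*$. Then $\mathfrak h_a^+(\xi)$ depends measurably on $\xi$, and the limit
$$\Omega_a^+f:=\lim_{t\to\infty}e^{itH}M(t)\mathcal U(t)f,\qquad f\in\mathfrak H_a^+:=\int_{X_a}^\oplus\mathfrak h_a^+(\xi)d\xi,$$
exists. The operator $\Omega_a^+$ is unitary onto $\Ran1_{Z_a}(P^+)$, and $P^+\Omega_a^+=\Omega_a^+2\xi$. There is a measurable decomposition $\mathfrak h_a^+(\xi)=\bigoplus_{\tau\in\mathcal T_a}\mathfrak h^+_{a,\tau}(\xi)$ in which $(\Omega_a^+)^*H\Omega_a^+$ acts as $|\xi|^2+\tau$. In particular asymptotic absolute continuity holds.
\end{thm}

Complex conjugation together with $\xi\mapsto-\xi$ gives the corresponding objects for $t\to-\infty$. We define the spaces of amplitudes and the generalized Fourier transforms by
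\begin{gather*}
\mathfrak K^\pm(\lambda):=\bigoplus_{a\neq a_{\max}}\ \bigoplus_{\tau\in\mathcal T_a,\,\tau<\lambda}\int_{C_a}^\oplus\mathfrak h_{a,\tau}^\pm(\sqrt{\lambda-\tau}\,\omega)d\omega,\\
(\mathcal G^\pm\psi)_{a,\tau}(\lambda,\omega):=2^{-1/2}(\lambda-\tau)^{(n_a-2)/4}((\Omega_a^\pm)^*\psi)_\tau(\sqrt{\lambda-\tau}\,\omega).
\end{gather*}

\begin{cor}\label{cor}
For $\mu>\mu_*$ the maps $\mathcal G^\pm:\mathcal H_{pp}(H)^\perp\to\int^\oplus\mathfrak K^\pm(\lambda)d\lambda$ are unitary. They turn $H$ into $\lambda$ and $P^\pm$ into $2\sqrt{\lambda-\tau}\,\omega$. Moreover $\mathcal G^+(\mathcal G^-)^*=\int^\oplus\hat S(\lambda)d\lambda$, and the scattering matrix $\hat S(\lambda)$ is unitary for a.e.\ $\lambda$.
\end{cor}

\begin{rem}
Suppose $|x^a|u_\alpha\in L^2$, as is the case for non-threshold channels \cite{FH}. By \eqref{Wb} and Cook's method, $\lim\mathcal U(t,\xi)^*e^{-itE_\alpha}u_\alpha$ exists and belongs to $\mathfrak h_a^+(\xi)$. On the multiples of this section, $\Omega_a^+$ is the wave operator of the channel $\alpha$ with the modifier $M(t)$.
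\end{rem}

The exponent $\mu_*$ cannot be lowered, whatever modifiers and internal spaces are used.

\begin{thm}\label{main2}
Let $d\geq2$ and $0<\mu<\mu_*$. There are real $V_{12},V_{13},V_{23}\in C^\infty(\R^d)$ with $|\partial^\gamma V_{ij}(x)|\leq C_\gamma\langle x\rangle^{-\mu-|\gamma|}$ for all $\gamma$ such that the following holds. Let $H$ be the Hamiltonian of three particles of equal mass with these pair potentials, with the center of mass removed, and let $a=\{(12),(3)\}$. Then there are an open cone $\Gamma\neq\emptyset$ in a hyperplane of $X_a\simeq\R^d$ and an isometry $\Omega:L^2(\Gamma,d^{d-1}\xi)\to L^2(X)$ such that
$$P^+\Omega=\Omega\,2\xi,\qquad H\Omega=\Omega|\xi|^2.$$
Thus $1_\Gamma(P^+)\neq0$, although $\Gamma\subset Z_a$ is a null set of $X_a$.
\end{thm}

For $d=2$ the cone is a ray, so that all these states leave in a single direction. The next theorem shows that the singular channel can be seen in a collision.

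\begin{thm}\label{main3}
Let $H$ and $\Gamma$ be as in Theorem \ref{main2}. Let $I\subset(0,\infty)$ be a compact interval and $0\neq\psi\in\Ran1_I(H)$. There is a real $V_0\in C_0^\infty(X)$ such that, for all small $\eta\neq0$ and $H_\eta:=H+\eta V_0$,
$$1_\Gamma(P_\eta^+)\lim_{t\to-\infty}e^{itH_\eta}e^{-itH}\psi\neq0 .$$
Here $P^+_\eta$ is the asymptotic velocity of $H_\eta$.
\end{thm}

If $\psi$ comes in through an ordinary channel, this is a collision whose outgoing angular distribution is not given by a differential cross section.

\section{Propagation estimates and the size of clusters}\label{s3}
The results of this section will be applied both to $X$ and to the subsystems $X^a$. We let $0<\nu<\min\{\mu,1/2\}$ and $\delta_0:=2/(2+\nu)\in(4/5,1)$. Estimates involving $t$ are asserted for large $t$.

Let $k\geq0$, and let $H'$ be $0$ or $-\Delta$ on $\R^k$. Let $W(t)$ be any real smooth function on $X\times\R^k$ which is bounded with its derivatives locally in $t$ and satisfies $|\nabla_xW|+|\Delta_xW|\leq C\langle t\rangle^{-1-\nu}$. We call the propagator $U(t)$ of $H+H'+W(t)$ \emph{admissible for $X$}. We denote its Heisenberg derivative by $\bD$, and write $\psi_t:=U(t)\psi$ and $\langle A\rangle_t:=(A\psi_t,\psi_t)$. The space $\mathcal H^s$ has the norm $\|\psi\|_s:=\|\langle D_x\rangle^s\psi\|$. Since $\|(\bD H)\psi\|\leq Ct^{-1-\nu}\|\psi\|_1$, both $U(t)$ and $U(t)^*$ are uniformly bounded on $\mathcal H^s$ for $0\leq s\leq2$. For compact $K\subset X$ we set
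$$\mathcal M_K(U):=\{\psi:\|1_{\{\operatorname{dist}(x/t,K)>\epsilon\}}\psi_t\|\to0\text{ for all }\epsilon>0\},\qquad\mathcal M_0:=\mathcal M_{\{0\}}.$$

\begin{lem}\label{kato}
(1) $\mathcal M_K(U)\cap\mathcal H^2$ is dense in $\mathcal M_K(U)$.

(2) Let $A(t)$ be a symmetric differential operator in $x$ of order at most one, whose coefficients are uniformly bounded with their derivatives. Let $U_1,U_2$ be admissible, with generators which agree on the support of $A(t)$. Suppose $\pm\bD A\leq N(t)$, where $\int^\infty\langle N(t)\rangle_tdt\leq C\|\psi\|_2^2$ for both evolutions. Then $U_2(t)^*A(t)U_1(t)\psi$ converges for $\psi\in\mathcal H^2$.
\end{lem}
\begin{proof}
(1) Put $R_\lambda:=(1+iH/\lambda)^{-1}$ for $\lambda\geq1$. As $\|\bD R_\lambda\|\leq C\lambda^{-1/2}t^{-1-\nu}$, the limit $\psi^\lambda:=\lim U(t)^*R_\lambda\psi_t$ exists, lies in $\mathcal H^2$, and tends to $\psi$ as $\lambda\to\infty$. If $\psi\in\mathcal M_K(U)$ then $\psi^\lambda\in\mathcal M_K(U)$, because $[R_\lambda,\varphi(x/t)]\to0$ for $\varphi\in C_0^\infty(X)$.

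(2) The derivative of $(AU_1\psi,U_2\phi)$ is bounded by $\|N^{1/2}U_1\psi\|\|N^{1/2}U_2\phi\|$. Hence $U_2^*AU_1\psi$ converges in $\mathcal H^{-2}$. It is bounded in $\mathcal H^1$, so it converges in $L^2$.
\end{proof}

We need Derezi\'nski's version of Graf's function \cite{Gr}.

\begin{lem}[\cite{De2}; see also \cite{DG,AIIS}]\label{graf}
There are a smooth convex function $r\geq1$ on $X$ and constants $c,C>0$ such that
\begin{itemize}
\item[(1)] $\partial^\gamma(x\cdot\nabla)^l(r^2-|x|^2)$ is bounded for all $\gamma,l$;
\item[(2)] for every $b$ we have $\nabla^br(x)=0$ when $|x^b|\leq c$;
\item[(3)] for every $x$ there is $b$ with $|x^b|\leq C$ and $\nabla^2(r^2)(x)\geq c\Pi_b$.
\end{itemize}
\end{lem}

We call a real smooth function $m$ \emph{adapted} if it satisfies (2) for some $c>0$, and if $\nabla m$, $m-x\cdot\nabla m$ and $x\cdot(\nabla^2m)x$ are bounded with all their derivatives. By (1), $r$ is adapted. For $\theta\in\{\delta_0,1\}$ and $m_t:=t^\theta m(x/t^\theta)$ we have $\bD m_t=2\re(\nabla m_t\cdot D)+\partial_tm_t$ and
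\begin{equation}\label{vir}
\bD^2m_t=Q_m+O(t^{-\theta(1+\nu)}),\qquad Q_m:=(2D-\theta x/t)\cdot(\nabla^2m_t)(2D-\theta x/t).
\end{equation}
Indeed, $\bD m_t$ commutes with $V_b^s$ for large $t$, and $\bD^2m_t-Q_m$ is the function
$$\theta(\theta-1)t^{\theta-2}(m-x\cdot\nabla m)(x/t^\theta)-\Delta^2m_t-2\nabla m_t\cdot\nabla\Big(W+\sum V_b^l\Big).$$
Here $\nabla m_t\cdot\nabla V_b^l$ vanishes for $|x^b|\leq ct^\theta$, and $2-\delta_0=\delta_0(1+\nu)$.

The next proposition is a form of Derezi\'nski's bound on the size of clusters \cite{De2}. We prove it because we need it for several different evolutions.

\begin{pro}\label{size}
Let $\delta_0<\delta<1$.
\begin{itemize}
\item[(1)] There is a function $0\leq\chi(t,x)\leq1$ supported in $|x|\leq3t^\delta$ such that, for every admissible $U$, the operators $U(t)^*\chi(t)U(t)$ converge strongly to the orthogonal projection onto $\mathcal M_0(U)$.
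\item[(2)] If the generators of admissible $U_1,U_2$ agree in $|x|\leq3t^\delta$, then $U_2(t)^*U_1(t)$ converges strongly on $\mathcal M_0(U_1)$ to a unitary map onto $\mathcal M_0(U_2)$.
\end{itemize}
\end{pro}

For the proof we put $r_t:=t^{\delta_0}r(x/t^{\delta_0})$ and $B:=\bD r_t$. Thus $\bD B=Q_r+O(t^{\delta_0-2})$ with $Q_r\geq0$.

\begin{lem}\label{comm}
Let $f\in C_0^\infty((0,\infty))$ be real and $F(\sigma):=\int_{-\infty}^\sigma f^2$. There are functions $F_t$ with $\sup|F_t-F|=O(t^{-\infty})$ such that
$$\bD F_t(\Lambda B)\geq\dot\Lambda Bf(\Lambda B)^2-C\Lambda t^{\delta_0-2}\langle D\rangle^4,$$
both for $\Lambda=t^{1-\delta}$ and, uniformly, for constants $\Lambda\in[1,t^{1-\delta}]$.
\end{lem}
\begin{proof}
Write $f(\sigma)=\int\hat f(l)e^{il\sigma}dl$. Define $f_t$ by multiplying $\hat f$ by a smooth even function of $l/t^{1/2}$ which is supported in $[-1,1]$ and equals $1$ near $0$. Then $f_t-f$ and $\partial_tf_t$ are $O(t^{-\infty})$ in the Schwartz space. Put $F_t(\sigma):=\int_{-\infty}^\sigma f_t^2$ and $A:=\Lambda B$.

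The group $e^{ilA}$ is a weighted composition with the flow of $2\Lambda\nabla r_t$. The derivatives of this field and of $\Lambda\partial_tr_t$ are $O(\Lambda t^{-\delta_0})=O(t^{-3/5})$. So $e^{ilA}$ is uniformly bounded on $\mathcal H^2$ for $|l|\leq2t^{1/2}$, and as forms on $\mathcal H^2$
$$\bD F_t(A)=(\partial_tF_t)(A)+\int\widehat{f_t^2}(l)\int_0^1e^{i\vartheta lA}(\bD A)e^{i(1-\vartheta)lA}d\vartheta\,dl .$$
We insert $\bD A=\dot\Lambda B+\Lambda Q_r+O(\Lambda t^{\delta_0-2})$. The commutator $[Q_r,A]$ is of second order, with coefficients $O(\Lambda t^{-2\delta_0})$. Hence $\Lambda Q_r$ contributes $\Lambda f_t(A)Q_rf_t(A)\geq0$, up to an error $O(\Lambda^2t^{-2\delta_0})$. Finally $\Lambda t^{-2\delta_0}\leq t^{\delta_0-2}$, because $\delta+3\delta_0>3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{size}]
Put $\rho:=t^{-\delta}r_t$, $\beta:=t^{1-\delta}B$ and $\epsilon:=\delta-\delta_0$, so that $t\bD\rho=\beta-\delta\rho$. Choose a smooth function $\eta$ increasing from $0$ to $1$ such that $(\eta^2)'=g^2$ with $g\in C_0^\infty((1,2))$. For $L\geq1$ write $\eta_L:=\eta(\rho/L)$ and $g_L:=g(\rho/L)$. We take $\chi:=1-\eta_1^2$.

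Let $F_1,F_2$ be as in Lemma \ref{comm}, increasing from $0$ to $1$ within $(1/4,1/2)$ and $(3,4)$ respectively. Let $F_3$ correspond to an $f$ which equals $1$ on $[1/4,4]$. Under $\bD$ these functions are understood to be replaced by their modifications from Lemma \ref{comm}.

(i) The commutator of $\eta_L$, or of a $C_0^\infty$ function of $\rho/L$, with $\beta$ or $F_j(\beta)$ is $O(t^{1-2\delta})$. Also $\|\beta\psi\|\leq Ct^{1-\delta}\|\psi\|_1$, and $2-3\delta<-\epsilon$. Hence products of these factors which contain $\beta$ at most once can be reordered with an error $O(t^{-\epsilon})$ as forms on $\mathcal H^2$. We have $1\leq\rho/L\leq2$ on $\supp g_L$. Lemma \ref{comm} therefore gives, up to such errors and uniformly in $L$,
\begin{align}
-t\bD\big(\eta_L(1-F_1(\beta))\eta_L\big)&\geq g_L(\delta-\beta/L)(1-F_1(\beta))g_L,\label{p1}\\
t\bD\big(\eta_1F_2(\beta)\eta_1\big)&\geq g_1(\beta-2)F_2(\beta)g_1,\notag\\
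t\bD F_3(\beta)&\geq c\,g_1\beta f(\beta)^2g_1.\notag
\end{align}
The right-hand sides are nonnegative, and for $L=1$ their sum dominates a positive multiple of $g_1\langle\beta\rangle g_1$. The observables on the left are bounded, so
$$\int^\infty\big\langle g_1\langle\beta\rangle g_1\big\rangle_t\frac{dt}t\leq C\|\psi\|_2^2 .$$
Since $t\bD\chi=-g_1(\beta-\delta\rho)g_1$, Lemma \ref{kato} shows that $U_2^*\chi U_1$ converges strongly.

(ii) Let $\psi\in\mathcal M_0(U)\cap\mathcal H^2$. We show that $F_1(\beta)\psi_t\to0$. Fix a large $t_0$ and put $\Lambda:=t_0^{1-\delta}$. Let $\vartheta:=\vartheta_0(r_t/t)$, where $\vartheta_0\in C_0^\infty(\R)$ is real and $\vartheta_0(0)=\vartheta_0'(0)=1$. The vectors $(\vartheta-1)\psi_t$ and $(\vartheta_0'(r_t/t)-1)\psi_t$ tend to $0$ in $L^2$, and by interpolation in $\mathcal H^1$. Thus $(t\bD\vartheta-B)\psi_t\to0$, and by Lemma \ref{comm}
$$\big\langle t\bD(\vartheta F_1(\Lambda B)\vartheta)\big\rangle_t\geq2\langle BF_1(\Lambda B)\rangle_t-o(1)\geq(2\Lambda)^{-1}\langle F_1(\Lambda B)\rangle_t-o(1).$$
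As $\int^\infty dt/t=\infty$, we get $\liminf\langle F_1(\Lambda B)\rangle_t=0$. Integrating the inequality of Lemma \ref{comm} from $t_0$ now yields $\langle F_1(\beta)\rangle_{t_0}\leq Ct_0^{-\epsilon}$, which proves the claim.

(iii) For the same $\psi$, (ii) and \eqref{p1} give
$$\limsup_{t\to\infty}\|\eta_L\psi_t\|^2\leq\langle\eta_L^2\rangle_{t_0}+Ct_0^{-\epsilon}.$$
Letting $L\to\infty$ and then $t_0\to\infty$, we see that the left-hand side tends to $0$ as $L\to\infty$. This also holds with $\delta$ replaced by a smaller number in $(\delta_0,\delta)$. Therefore $(1-\chi)\psi_t\to0$, and by density this is true for all $\psi\in\mathcal M_0(U)$.

The self-adjoint operator $\lim U^*\chi U$ has its range in $\mathcal M_0(U)$ and is the identity there. This proves (1). Statement (2) follows from (i) and (iii), applied also with $U_1$ and $U_2$ interchanged.
\end{proof}

\section{Separation of the intercluster motion}\label{s4}
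We return to the notation of section \ref{s2}. Since $\nu>\mu_*$, we can fix $\delta$ with
\begin{equation}\label{crit}
2/(2+\nu)<\delta<1/2+\nu .
\end{equation}
Let $U(t)$ be the propagator of $H^a-\Delta_a+W(t,x)$. It is admissible both for $X$ and for $X^a$. We write $\mathcal M^a$ for the space $\mathcal M_0$ taken with respect to $X^a$, and put $W_0(t,x_a):=W(t,x_a)$.

\begin{lem}\label{cl}
For large $T$ the problem \eqref{ham} has a unique solution, and $q(t,\cdot)$ is a diffeomorphism of $X_a$ for $t>0$. Moreover $q(t,\xi)/t\to2\xi$ uniformly, and
$$\partial_tS+|\nabla S|^2+W_0=0,\qquad|\partial^\gamma(\nabla S-x_a/2t)|\leq C_\gamma t^{-\nu-|\gamma|}.$$
\end{lem}
\begin{proof}
The problem is equivalent to
$$\frac{q(t)}{2t}=\xi+\int_T^\infty\min\{t'/t,1\}\nabla W_0(t',q(t'))dt'.$$
By \eqref{Wb} the right-hand side is a contraction, with constant $O(T^{-\nu})$, in the supremum norm of $q/2t$. Differentiating in $\xi$, we find that $q/2t-\xi$ and $p-\xi$ are $O(\max\{t,T\}^{-\nu})$ together with all their $\xi$-derivatives. So $q(t,\cdot)$ is a diffeomorphism. All trajectories start at the origin, and hence the action satisfies $\nabla S(t,q)=p$ and the Hamilton--Jacobi equation. The last estimate follows by the chain rule.
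\end{proof}

We apply Proposition \ref{size} (1) to $\mathcal U(t,\xi)$ and to $\mathcal U(t)$. It shows that the projection onto $\mathfrak h_a^+(\xi)$ is strongly measurable and, by dominated convergence, that $\mathcal M^a(\mathcal U)=\mathfrak H_a^+$. The next proposition is the only place where the upper bound in \eqref{crit} is needed.

\begin{pro}\label{sep}
The operators $U(t)^*M(t)\mathcal U(t)$ converge strongly on $\mathfrak H_a^+$ to a unitary map onto $\mathcal M^a(U)$.
\end{pro}
\begin{proof}
Put $W_1:=(W-W_0)(1-\chi_0(|x^a|/3t^\delta))$. Then
$$|\partial_{x_a}^\gamma W_1|\leq C_\gamma t^{-\nu_1-|\gamma|},\qquad\nu_1:=1+\nu-\delta\in(1/2,1).$$
Define $\tilde U$ and $\tilde{\mathcal U}$ like $U$ and $\mathcal U$, with $W$ replaced by $W_0+W_1$. They are admissible for $X^a$, and Proposition \ref{size} (2) applies to the pairs $U,\tilde U$ and $\mathcal U,\tilde{\mathcal U}$. Since $M(t)$ commutes with functions of $x^a$, it suffices to show that $\tilde U^*M\tilde{\mathcal U}$ and its adjoint converge strongly.

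By Lemma \ref{cl}, $e^{-iS}\tilde U(t)f$ and $e^{-iS}M(t)\tilde{\mathcal U}(t)f$ solve
\begin{equation}\label{two}
i\partial_t\phi_t=\big(-\theta\Delta_a+2\re(\nabla S\cdot D_a)+H^a+W_1\big)\phi_t
\end{equation}
with $\theta=1$ and $\theta=0$ respectively. We take $f\in\mathcal S(X_a;L^2(X^a))$, a class which both evolutions preserve. For either value of $\theta$, the operator $N:=1-t^2\Delta_a$ satisfies
$$\bD N=-4t^2D_a\cdot\Big(\nabla^2S-\frac1{2t}\Big)D_a+t^2\Delta_a^2S-2t^2\re(\nabla_aW_1\cdot D_a).$$
Hence $\|(\bD N)\phi\|\leq Ct^{-1-\nu}\|N\phi\|+Ct^{-\nu_1}\|N^{1/2}\phi\|$. So $y:=\|N\phi_t\|$ obeys $\dot y\leq Ct^{-1-\nu}y+Ct^{-\nu_1}y^{1/2}$, and $y=O(t^{2-2\nu_1})$. Thus $\|\Delta_a\phi_t\|=O(t^{-2\nu_1})$ is integrable. The two generators in \eqref{two} differ by $\Delta_a$, and Cook's method applies in both directions.
\end{proof}

The comparison of $U$ with $e^{-itH}$ follows Graf \cite{Gr} and Derezi\'nski \cite{De2}. The spaces $\mathcal M_K$ below are taken with respect to $X$.

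\begin{pro}\label{loc}
Let $K\subset Z_a$ be compact. Then $e^{itH}U(t)$ converges strongly on $\mathcal M_K(U)$, and $U(t)^*e^{-itH}$ converges strongly on $\mathcal M_K(e^{-itH})$.
\end{pro}
\begin{proof}
Let $r^a$ be the function of Lemma \ref{graf} for $X^a$. Put $j(x):=j_1(x_a)j_2(r^a(x^a/\epsilon))$, where $j_1\in C_0^\infty(Z_a)$ equals $1$ near $K$ and $j_2\in C_0^\infty(\R)$ equals $1$ near $r^a(0)$. For small $\epsilon$ the function $j$ is adapted, equals $1$ near $K$, and vanishes near $X_b$ for $b\nleq a$. Hence the two generators agree on $\supp j(x/t)$ for large $t$.

The function $m:=(1+\eta^2r(x/\eta)^2)^{1/2}$, $\eta>0$, is adapted, and the convexity of $r$ gives $\nabla^2m\geq(2m^3)^{-1}(\nabla^2r^2)(x/\eta)$. If $\eta$ is small and $|x^b|\leq C\eta$, then $\nabla^2j(x)=\Pi_b\nabla^2j(x)\Pi_b$. By Lemma \ref{graf} (3) we obtain $\pm\nabla^2j\leq C\nabla^2m$.

We now use \eqref{vir} with $\theta=1$. The operator $A:=\bD j_t$ satisfies $\pm\bD A\leq C(Q_m+t^{-1-\nu})$. As $\bD m_t$ is a bounded form on $\mathcal H^2$, we have $\int^\infty\langle Q_m\rangle_tdt\leq C\|\psi\|_2^2$ for both evolutions. So Lemma \ref{kato} (2) applies. The coefficients of $A-1$ vanish for $x/t$ near $K$, and by interpolation $(A-1)\psi_t\to0$ for $\psi\in\mathcal M_K\cap\mathcal H^2$. Lemma \ref{kato} (1) completes the proof.
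\end{proof}

\section{A chain of wells for a decaying potential}\label{s5}
This section and the next do not use the notation of sections \ref{s3} and \ref{s4}. Let $0<\mu<\mu_*$. Then we can fix $\kappa$ with
\begin{equation}\label{kappa}
1+\mu/2<\kappa<2/(1+2\mu).
\end{equation}
We put $\sigma:=\kappa-1-\mu/2$ and
$$z_n:=2^n,\qquad\lambda_n:=z_n^{-1-\mu/2},\qquad\tau_n:=z_n^{-\sigma},$$
so that $\tau_n\lambda_n=z_n^{-\kappa}$. Throughout this section $n$ is large. We write $A\lesssim B$ for $A\leq Cn^CB$, and $A\approx B$ for $A\lesssim B\lesssim A$.

\begin{pro}\label{chain}
There are a real smooth function $v$ with $v^{(l)}(z)=O(z^{-\mu-l})$ as $z\to+\infty$, positive numbers $j_n\approx z_n^{-\kappa}$, and real $e_n\in H^2(\R)$ supported in $[z_n/4,8z_n]$, such that $h:=-\partial_z^2+v$ has the following properties.
\begin{itemize}
\item[(1)] $|(e_n,e_m)-\delta_{nm}|\lesssim\tau_n$.
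\item[(2)] $\|he_n-j_ne_{n+1}-j_{n-1}e_{n-1}\|\lesssim\tau_nz_n^{-\kappa}$.
\item[(3)] Let $q(z)=z^p(\log z)^L$ with $p,L\in\R$. There are numbers $\bar q_n$, and $b_n^q\in H^2(\R)$ supported in $[z_n/4,8z_n]$, such that $C^{-1}\leq\bar q_n/q(z_n)\leq C$ and
$$\|b_n^q\|\lesssim\tau_nz_n^\kappa q(z_n),\qquad\|(q-\bar q_n)e_n+hb_n^q\|\lesssim\tau_nq(z_n).$$
\end{itemize}
\end{pro}

\begin{proof}
(i) \emph{The potential.} Let $y_A$ solve $y''=(A^2-\zeta^2)y$ with $y(-A)=0$ and $y'(-A)=1$. It is increasing and convex on $[-A,A]$. The value $y_A(A)$ is continuous in $A$, and exceeds $e^{cA^2}$ for large $A$. We can thus choose $A_n\in[1,C\sqrt n]$ with $y_{A_n}(A_n)=1/\tau_n$.

Take a smooth $P\geq0$ on $(0,\infty)$ which vanishes only at the powers of $2$, satisfies $P(2z)=2^{-\mu}P(z)$, and equals $(z-1)^2$ for $|z-1|\leq1/8$. Take $\theta\in C_0^\infty((-1/8,1/8);[0,1])$ equal to $1$ on $[-1/16,1/16]$. With $t_n\in[0,1]$ to be chosen, set
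$$v(z):=-P(z)+\sum_n\lambda_nA_n^2\theta\Big(\frac z{z_n}-1\Big)-\sum_nt_nz_n^{-\mu}\theta\Big(\frac z{z_n}-\frac{11}8\Big).$$
This function satisfies the required bounds. For $|z-z_n|\leq z_n/16$, the equation $hy=0$ reads $\partial_\zeta^2y=(A_n^2-\zeta^2)y$ in the variable $\zeta:=\lambda_n^{1/2}(z-z_n)$. Put $z_n^\pm:=z_n\pm A_n\lambda_n^{-1/2}$. We call $[z_n^-,z_n^+]$ the $n$th barrier and $[z_n^+,z_{n+1}^-]$ the $n$th well. In the wells $v=-p^2$ with $p\geq0$. Outside the intervals $|z-z_n|\leq z_n/16$, $p$ is comparable to $z^{-\mu/2}$.

The Pr\"ufer angle of a solution, defined by $\tan\vartheta=py/y'$, satisfies $\vartheta'=p+(p'/2p)\sin2\vartheta$. Its increment over $[5z_n/4,3z_n/2]$ is $\int p+O(1)$. This increment is continuous in $t_n$, and changes by at least $cz_n^{1-\mu/2}$ as $t_n$ runs through $[0,1]$. So we can choose $t_n$ such that a nonzero real solution $\phi_n$ of $h\phi_n=0$ vanishes at both ends of $I_n:=[z_n^-,z_{n+1}^+]$. We normalize it by $\int_{I_n}\phi_n^2=1$.

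(ii) \emph{The size of solutions.} On the $n$th well put $k:=(\lambda_n+p^2)^{1/2}$, so that $\int k^{-1}dz\lesssim\lambda_n^{-1}$. For a real solution $y$ put $\mathcal N(y):=ky^2+k^{-1}y'^2$. We claim that $\mathcal N(y)(z)\approx\mathcal N(y)(z')$ for any $z,z'$ in the well.

Within distance $\lambda_n^{-1/2}$ of its ends we use $|(\log\mathcal N)'|\leq|k'|/k+\lambda_n/k$, whose integral is $O(\log n)$. On the rest of the well $k\leq Cp$ and $|p'|\leq Cp^2$. There, with $\omega:=p^{-1/2}$, the quantity $\mathcal N$ is comparable to $(y/\omega)^2+(\omega y'-\omega'y)^2$, whose logarithmic derivative is bounded by $|\omega\omega''|$. Near the $n$th barrier $|\omega\omega''|dz\leq C(\zeta-A_n)^{-5/2}d\zeta$, and likewise near the next one. In between, $|\omega\omega''|\leq Cz^{\mu/2-2}$. So $\int|\omega\omega''|dz\leq C$, which proves the claim.

On the two barriers in $I_n$, in their respective variables $\zeta$, the function $\phi_n$ equals
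$$\phi_n(z_n^+)\tau_ny_{A_n}(\zeta)\quad\text{and}\quad\phi_n(z_{n+1}^-)\tau_{n+1}y_{A_{n+1}}(-\zeta).$$
Since $y_A'(A)\leq1+2A^3y_A(A)$, at both ends of the well we have $|\phi_n'|\lesssim\lambda_n^{1/2}|\phi_n|$, and hence $\mathcal N(\phi_n)\approx\lambda_n^{1/2}\phi_n^2$. It follows that $\int_{I_n}\phi_n^2\approx\mathcal N(\phi_n)/\lambda_n$; the lower bound comes from the convexity of $|\phi_n|$ on a barrier. Thus $\mathcal N(\phi_n)\approx\lambda_n$ in the $n$th well, and $|\phi_n|\approx\lambda_n^{1/4}$ at its ends. At the ends of $I_n$ we get $|\phi_n'|\approx\tau_n\lambda_n^{3/4}$. So $\mathcal N(\phi_n)\approx\tau_n^2\lambda_n$ in the two neighboring wells.

Evaluating the Wronskian $j_n:=\phi_n'\phi_{n+1}-\phi_n\phi_{n+1}'$ at $z_{n+1}^+$, we find $|j_n|\approx\tau_n\lambda_n$. We choose the signs of the $\phi_n$ so that $j_n>0$. The Wronskian of $y_A(\zeta)$ and $y_A(-\zeta)$ has modulus $y_A(A)$, and $y_A\leq2Ay_A'$ on $[-A,A]$. So $y_A(\zeta)y_A(-\zeta)\leq2Ay_A(A)$ there, and
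\begin{equation}\label{over}
\int_{I_n\cap I_{n+1}}|\phi_n\phi_{n+1}|dz\lesssim\tau_n .
\end{equation}

Define $m_n$ to be $(\lambda_n/k)^{1/2}$ on the $n$th well, $|\phi_n|$ on the two barriers in $I_n$, and $0$ elsewhere. Then $\|m_n\|\lesssim1$, and $|\phi_n|\lesssim m_n$ on $I_n$. Let $\chi_n:=\chi(z/z_n)$, where $\chi\in C_0^\infty((5/8,3))$ equals $1$ on $[3/4,5/2]$. The bound in the neighboring wells gives
\begin{equation}\label{cut}
\|(\chi_n-1_{I_n})\phi_n\|\lesssim\tau_n,\qquad h(\chi_n\phi_n)=r_n^++r_n^-,\quad|r_n^\pm|\lesssim\tau_n\lambda_nm_{n\pm1}.
\end{equation}
Integration by parts shows that $(r_n^+,\phi_{n+1})=j_n$ and $(r_n^-,\phi_{n-1})=j_{n-1}$.

(iii) \emph{The nonhomogeneous equation.} Let $r$ be real with $|r|\lesssim m_n$. We claim that there is a real $b\in H^2(\R)$ supported in $\supp\chi_n$ such that
\begin{equation}\label{solve}
\|b\|\lesssim\lambda_n^{-1},\qquad\|hb-r+(r,\phi_n)\chi_n\phi_n\|\lesssim\tau_n .
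\end{equation}
By \eqref{cut} we may subtract $(r,\phi_n)1_{I_n}\phi_n$ from $r$ and assume $(r,\phi_n)=0$. Let $\psi$ be the solution with $\psi(z_n^+)=0$ and $\phi_n\psi'-\phi_n'\psi=1$. In the well $\mathcal N(\psi)\approx\lambda_n^{-1}$, so $|\psi|\lesssim\lambda_n^{-1}m_n$. On the barriers $(\psi/\phi_n)'=\phi_n^{-2}$, and $|\phi_n|$ decreases away from the well. Hence $|\psi\phi_n|\lesssim\lambda_n^{-1/2}$ there. Consequently $\int|\psi r|\lesssim\lambda_n^{-1}$. The function
$$b_0(z):=\phi_n(z)\int_{z_n^+}^z\psi r-\psi(z)\int_{z_n^-}^z\phi_nr$$
solves $hb_0=r$. Its second term vanishes outside $I_n$. On a barrier we integrate from the outer end and get $|\int_{z_n^-}^z\phi_nr|\lesssim\lambda_n^{-1/2}\phi_n(z)^2$. Thus $|b_0|\lesssim\lambda_n^{-1}m_n$ on $I_n$. On either side of $I_n$, $b_0$ is $\phi_n$ times a constant of size $\lesssim\lambda_n^{-1}$. By \eqref{cut}, $b:=\chi_nb_0$ satisfies \eqref{solve}.

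(iv) Apply (iii), with index $n\pm1$, to $r_n^\pm/(\tau_n\lambda_n)$. This gives $b^\pm$ with $\|b^\pm\|\lesssim\tau_n$ such that $e_n:=\chi_n\phi_n-b^+-b^-$ satisfies
$$\|he_n-j_n\chi_{n+1}\phi_{n+1}-j_{n-1}\chi_{n-1}\phi_{n-1}\|\lesssim\tau_n^2\lambda_n,\qquad\|e_n-1_{I_n}\phi_n\|\lesssim\tau_n .$$
Together with \eqref{over} this proves (1) and (2). For (3), put $\bar q_n:=\int_{I_n}q\phi_n^2$ and apply (iii) to $(\bar q_n-q)1_{I_n}\phi_n/q(z_n)$.
\end{proof}

\section{Approximate eigenfunctions for the transverse motion}\label{s6}
We keep the notation of Proposition \ref{chain}. By \eqref{kappa} we can fix $\epsilon>0$ so small that $\delta:=(1-5\epsilon)/\kappa$ satisfies
\begin{equation}\label{eps}
1/2+\mu+4\epsilon<\delta<1-5\epsilon,\qquad\sigma\delta\geq6\epsilon .
\end{equation}
Let $s$ be a large parameter and $R:=s^\delta$. From now on $A\lesssim B$ means $A\leq C(\log s)^CB$. A function $p(s)$ has \emph{order} $m$ if $|p^{(l)}(s)|\lesssim s^{m-l}$ for all $l$. We set
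$$q_0:=z^{-\kappa}(\log z)^L,\qquad q_1:=z,\qquad q_2:=z^{-2(1-\epsilon)/\delta}.$$
Here $L$ and $n_0\geq8$ are fixed so large that $j_{n-1},j_n\leq\bar q_{0,n}/n$ for $n\geq n_0$. We put $\gamma:=q_0(R)\approx s^{-1+5\epsilon}$ and $f:=\gamma/R$. With $Y=(u,w)\in\R\times\R^{d-1}$ we consider
\begin{equation}\label{K}
K(s):=h-q_0(z)-(f+gu)z+q_2(z)|w|^2-\Delta_Y+g\rho u+m_0,
\end{equation}
where $g,\rho,m_0$ are functions of $s$.

\begin{pro}\label{quasi}
There are real $g,\rho,m_0$ of orders $-\frac32+\frac72\epsilon-\delta$, $\delta$ and $-1+5\epsilon$, and smooth families $\Phi(s),\Theta(s)\in H^2(\R_z\times\R^d_Y)$ supported in $z\geq z_{n_0}/4$, such that $\|\Phi(s)\|\to1$ and
\begin{gather}
\|K\Phi\|+\|K\Theta-2\partial_s\Phi\|\lesssim s^{-1-\epsilon},\label{q1}\\
\|\varpi^M\partial_s^l\Phi\|+s^\epsilon\|\varpi^M\partial_s^l\Theta\|\lesssim s^{-l}\qquad(M,l\geq0).\label{q2}
\end{gather}
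Here $\varpi:=z/R+R/z+s^{-(1-\epsilon)/2}|Y|$.
\end{pro}

We first study a discrete model on $\ell^2(\{n\geq n_0\})$. Let $\mathsf Q_i$ be the diagonal matrix with entries $\bar q_{i,n}$. Let $(\mathsf Tx)_n:=j_nx_{n+1}+j_{n-1}x_{n-1}$, where $x_{n_0-1}:=0$. Put
$$\mathsf A(s):=\mathsf Q_0+f\mathsf Q_1-\mathsf T,\qquad k_n:=|n-\log_2R|,\qquad[x]_M:=\sup_n2^{Mk_n}|x_n|.$$
Since $1<\kappa<2$, the diagonal entries $D_n$ of $\mathsf A$ satisfy
\begin{equation}\label{D}
C^{-1}2^{k_n}\gamma\leq D_n\leq C4^{k_n}\gamma .
\end{equation}
The operator $\mathsf A$ is positive, has compact resolvent, and has negative entries next to the diagonal. Its lowest eigenvalue $E\in(0,C\gamma]$ is therefore simple, with a positive normalized eigenvector $\mathsf c$. Let $\Pi$ be the projection onto $\mathsf c$, and $\mathsf G:=(\mathsf A-E)^{-1}(1-\Pi)$. We define
$$\rho:=(\mathsf Q_1\mathsf c,\mathsf c),\qquad\beta:=(\mathsf G(\mathsf Q_1-\rho)\mathsf c,(\mathsf Q_1-\rho)\mathsf c),\qquad\omega_1:=(\mathsf Q_2\mathsf c,\mathsf c)^{1/2}.$$

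\begin{lem}\label{jac}
For all $l\geq0$ and $M\geq1$ there is $M'$ such that
$$[\partial_s^l\mathsf c]_M\lesssim s^{-l},\qquad[(\partial_s^l\mathsf G)y]_M\lesssim s^{-l}\gamma^{-1}[y]_{M'}.$$
The functions $E,\rho,\beta,\omega_1$ have orders $-1+5\epsilon$, $\delta$, $2\delta+1-5\epsilon$ and $-1+\epsilon$. Moreover $\beta\approx R^2/\gamma$ and $\omega_1\approx s^{-1+\epsilon}$.
\end{lem}
\begin{proof}
Let $(\mathsf A-E')x=y$ with $x\in\ell^2$ and $|E'|\leq C\gamma$. When $k_n$ exceeds a constant, \eqref{D} gives
$$|x_n|\leq\tfrac2n(|x_{n-1}|+|x_{n+1}|)+C\gamma^{-1}|y_n|.$$
Multiply this by $\min\{B,2^{Mk_{\max\{n,n_1\}}}\}$, where $n_1\geq2^{M+4}$ is a fixed integer, and take the supremum over $n$. The first term on the right is absorbed. Letting $B\to\infty$ we obtain
\begin{equation}\label{CT}
[x]_M\leq C_M(\|x\|+\gamma^{-1}[y]_M).
\end{equation}

Hence there is a constant $k_*$ such that every normalized eigenvector with eigenvalue at most $E+\gamma$ has norm at most $1/10$ outside $\mathcal I:=\{n:k_n\leq k_*\}$. We take $k_*$ so large that $\bar q_{1,n}$ varies by at least $R$ on $\mathcal I$. The eigenvalue equation gives $D_n\mathsf c_n\geq j_n\mathsf c_{n+1}+j_{n-1}\mathsf c_{n-1}$. Since $j_n\approx\gamma$ on $\mathcal I$, it follows that $\mathsf c_n\approx1$ throughout $\mathcal I$.

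Next let $\tilde{\mathsf c}$ be a real normalized eigenvector with eigenvalue $E+e$, where $0<e\leq\gamma$. Then
$$j_n|\mathsf c_n\tilde{\mathsf c}_{n+1}-\mathsf c_{n+1}\tilde{\mathsf c}_n|=e\Big|\sum_{m\leq n}\mathsf c_m\tilde{\mathsf c}_m\Big|\leq e .$$
So the oscillation of $\tilde{\mathsf c}_n/\mathsf c_n$ on $\mathcal I$ is $\lesssim e/\gamma$. If it were at most $1/10$, we would have $\|\tilde{\mathsf c}-\theta\mathsf c\|\leq(2+|\theta|)/10$ for some real $\theta$. This contradicts $\|\tilde{\mathsf c}-\theta\mathsf c\|^2=1+\theta^2$. Thus $\|\mathsf G\|\lesssim\gamma^{-1}$, and \eqref{CT} gives the bounds on $\mathsf c$ and $\mathsf G$ for $l=0$.

The bounds for $l>0$ and the orders follow by induction from $\partial_s\mathsf A=f'\mathsf Q_1$, $\partial_sE=f'\rho$, $\partial_s\mathsf c=-f'\mathsf G\mathsf Q_1\mathsf c$ and
$$\partial_s\mathsf G=f'\big(\mathsf G^2\mathsf Q_1\Pi+\Pi\mathsf Q_1\mathsf G^2-\mathsf G(\mathsf Q_1-\rho)\mathsf G\big).$$

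Finally, $\mathsf c_n\approx1$ on $\mathcal I$ gives the lower bound for $\omega_1$. It also gives $R\lesssim\|x\|$ for $x:=(\mathsf Q_1-\rho)\mathsf c$. As $x\perp\mathsf c$, we have $\|x\|^4\leq\beta\,((\mathsf A-E)x,x)\lesssim\beta\gamma R^2$. This is the lower bound for $\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{quasi}]
We choose
$$\omega_0:=s^{-1+\epsilon},\qquad g:=\omega_0\beta^{-1/2},\qquad m_0:=E-\omega_0-(d-1)\omega_1 .$$
By Lemma \ref{jac} these functions have the stated orders.

(i) We make a Born--Oppenheimer expansion in the discrete model. Let $\mathcal S^m$ consist of the smooth sequences $F=(F_n(s,Y))_{n\geq n_0}$ such that for all $\alpha,\alpha',l,M$
$$\|Y^\alpha\partial_Y^{\alpha'}\partial_s^lF_n\|_{L^2(\R^d)}\lesssim s^{m-l+(|\alpha|-|\alpha'|)(1-\epsilon)/2}\,2^{-Mk_n}.$$
Replacing $h$ by $\mathsf T$ and $q_i$ by $\mathsf Q_i$ in \eqref{K}, we get $\mathsf K=\mathsf K_0+\mathsf K_1+\mathsf K_2$ with
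\begin{gather*}
\mathsf K_0:=-(\mathsf A-E),\qquad\mathsf K_1:=-gu(\mathsf Q_1-\rho),\\
\mathsf K_2:=-\Delta_Y+\mathsf Q_2|w|^2-\omega_0-(d-1)\omega_1.
\end{gather*}
By Lemma \ref{jac}, the operators $\mathsf K_1$, $\mathsf K_2$ and $\mathsf G$ change the index $m$ by $-1+3\epsilon$, $-1+\epsilon$ and $1-5\epsilon$ respectively. For a scalar function $\varphi(s,Y)$ with $\varphi\mathsf c\in\mathcal S^m$ put
$$\mathcal D\varphi:=\big(1+\mathsf G\mathsf K_1+\mathsf G(\mathsf K_2+\mathsf K_1\mathsf G\mathsf K_1)\big)\varphi\mathsf c\in\varphi\mathsf c+\mathcal S^{m-2\epsilon}.$$
From $\mathsf K_0\mathsf G=\Pi-1$, $\Pi\mathsf K_1\Pi=0$ and $g^2\beta=\omega_0^2$ we obtain
\begin{gather}
\mathsf K\mathcal D\varphi\in(\mathcal O\varphi)\mathsf c+\mathcal S^{m-1-\epsilon},\label{dress}\\
\mathcal O:=-\Delta_Y+\omega_0^2u^2+\omega_1^2|w|^2-\omega_0-(d-1)\omega_1.\notag
\end{gather}
The term $\omega_0^2u^2$ comes from $\mathsf K_1\mathsf G\mathsf K_1$. It is confining because $0$ is the highest eigenvalue of $\mathsf K_0$.

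Let $\varphi_0$ be the normalized positive Gaussian with $\mathcal O\varphi_0=0$, and let $\omega_{(i)}\in\{\omega_0,\omega_1\}$ be the frequency of the variable $Y_i$. The function $\psi_i:=(1-2\omega_{(i)}Y_i^2)\varphi_0$ satisfies $\mathcal O\psi_i=4\omega_{(i)}\psi_i$, and $\partial_s\varphi_0=\sum_i\omega_{(i)}'\psi_i/4\omega_{(i)}$. So $\varphi_1:=\sum_i\omega_{(i)}'\psi_i/16\omega_{(i)}^2$ solves $\mathcal O\varphi_1=\partial_s\varphi_0$, and $\varphi_1\mathsf c\in\mathcal S^{-\epsilon}$. We set
$$\Phi^\flat:=\mathcal D\varphi_0\in\mathcal S^0,\qquad\Theta^\flat:=2\mathcal D\varphi_1-2\varphi_0\mathsf G\partial_s\mathsf c\in\mathcal S^{-\epsilon}.$$
The last term belongs to $\mathcal S^{-5\epsilon}$, and $\partial_s\mathsf c\perp\mathsf c$. Therefore \eqref{dress} gives
\begin{equation}\label{disc}
\mathsf K\Phi^\flat\in\mathcal S^{-1-\epsilon},\qquad\mathsf K\Theta^\flat-2\partial_s\Phi^\flat\in\mathcal S^{-1-2\epsilon}.
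\end{equation}

(ii) We transfer these sequences to functions of $z$. Write $K=h+\sum_{i=0}^2c_iq_i+\mathcal L$, where $c_0:=-1$, $c_1:=-f-gu$, $c_2:=|w|^2$ and $\mathcal L:=-\Delta_Y+g\rho u+m_0$. For $F\in\mathcal S^m$ put
$$\mathcal J_0F:=\sum_nF_ne_n,\qquad\mathcal J_1F:=\sum_{n,i}c_iF_nb_n^{q_i},\qquad\mathcal J:=\mathcal J_0+\mathcal J_1 .$$
Because of the factors $2^{-Mk_n}$, we may replace $z_n$ by $R$ and $n$ by $\log s$ when we insert the bounds of Proposition \ref{chain} into such sums. Each $c_iq_i(R)$, and also $\mathcal L$, maps $\mathcal S^m$ into $\mathcal S^{m-1+5\epsilon}$. Moreover $R^\kappa=s^{1-5\epsilon}$ and $R^{-\sigma}\leq s^{-6\epsilon}$. Hence
\begin{equation}\label{J}
\|\varpi^M\partial_s^l\mathcal J_0F\|\lesssim s^{m-l},\qquad\|\varpi^M\partial_s^l\mathcal J_1F\|\lesssim s^{m-l-6\epsilon}.
\end{equation}
Up to the term $j_{n_0-1}F_{n_0}e_{n_0-1}=O(s^{-\infty})$, the difference $K\mathcal JF-\mathcal J_0\mathsf KF$ equals
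\begin{multline*}
\sum_nF_n(he_n-j_ne_{n+1}-j_{n-1}e_{n-1})+\sum_{n,i}c_iF_n\big((q_i-\bar q_{i,n})e_n+hb_n^{q_i}\big)\\
+\Big(\sum_ic_iq_i+\mathcal L\Big)\mathcal J_1F .
\end{multline*}
By Proposition \ref{chain} (2) and (3), each of these terms has norm $\lesssim s^{m-1+5\epsilon}R^{-\sigma}\leq s^{m-1-\epsilon}$.

We take $\Phi:=\mathcal J\Phi^\flat$ and $\Theta:=\mathcal J\Theta^\flat$. Then \eqref{q1} and \eqref{q2} follow from the last estimate, \eqref{disc} and \eqref{J}. Proposition \ref{chain} (1) gives $\|\Phi\|\to1$.
\end{proof}

\section{Completeness of the generalized Fourier transforms}\label{s7}
Here the notation is that of sections \ref{s2}--\ref{s4}.

\begin{proof}[Proof of Theorem \ref{main1} and Corollary \ref{cor}]
Measurability was shown before Proposition \ref{sep}. For $f\in\mathfrak H_a^+$ and $\varphi\in C_0^\infty(X)$, Lemma \ref{cl} and the definition of $\mathfrak h_a^+(\xi)$ give
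\begin{equation}\label{x/t}
\varphi(x/t)M(t)\mathcal U(t)f-M(t)\mathcal U(t)\varphi(2\xi)f\to0 .
\end{equation}
Suppose that $f(\xi)=0$ unless $2\xi$ lies in a compact set $K\subset Z_a$. Such $f$ are dense, because $Z_a$ has full measure in $X_a$. By \eqref{x/t}, the limit in Proposition \ref{sep} belongs to $\mathcal M_K(U)$. So $\Omega_a^+f$ exists by Proposition \ref{loc}. Thus $\Omega_a^+$ exists on $\mathfrak H_a^+$ and is isometric. By \eqref{x/t} we have $P^+\Omega_a^+=\Omega_a^+2\xi$, and hence $\Ran\Omega_a^+\subset\Ran1_{Z_a}(P^+)$.

Conversely, let $\psi\in\Ran1_K(P^+)$ with $K\subset Z_a$ compact. Then $\psi\in\mathcal M_K(e^{-itH})$. By Proposition \ref{loc}, $\lim U(t)^*e^{-itH}\psi$ exists, and it lies in $\mathcal M^a(U)$ since $K\subset X_a$. Proposition \ref{sep} now shows that $\psi\in\Ran\Omega_a^+$. Such $\psi$ are dense in $\Ran1_{Z_a}(P^+)$.

By Lemma \ref{vel}, the operator $(\Omega_a^+)^*(H-|P^+|^2/4)\Omega_a^+$ has spectrum in the countable set $\mathcal T_a$. Its eigenprojections commute with all bounded functions of $\xi$, so they are decomposable. Their fibers define $\mathfrak h^+_{a,\tau}(\xi)$. This proves the theorem.

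The sets $Z_a$, $a\neq a_{\max}$, form a partition of $X\setminus\{0\}$. So Lemma \ref{vel} and polar coordinates give the assertions on $\mathcal G^\pm$. The unitary operator $\mathcal G^+(\mathcal G^-)^*$ intertwines the multiplications by $\lambda$. It is therefore decomposable, and almost all of its fibers are unitary.
\end{proof}

\section{Existence of singular channels}\label{s8}
Here the notation is that of sections \ref{s5} and \ref{s6}.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $r_1,r_2,r_3\in\R^d$ be the positions of the particles, each of mass $1/2$. We use the orthonormal Jacobi coordinates $x:=(r_1-r_2)/\sqrt2$ and $y:=(2r_3-r_1-r_2)/\sqrt6$, so that $X_a=\{x=0\}$. With $\alpha:=1/\sqrt3$, the differences $r_3-r_2$ and $r_3-r_1$ equal $\sqrt{3/2}\,(y\pm\alpha x)$. Thus any operator
$$H=-\Delta_x-\Delta_y+V(x)+V_+(y+\alpha x)+V_-(y-\alpha x)$$
is a Hamiltonian with pair potentials. Write $x=(z,w)\in\R\times\R^{d-1}$ and $y=(u,y')$, where $y'=(s,s')\in\R\times\R^{d-2}$. With $s_0$ large, we choose
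\begin{align*}
V(x)&:=\chi_0\Big(\frac{8z}{z_{n_0}}\Big)\Big(1-\chi_0\Big(\frac{|w|}z\Big)\Big)\big(v(z)-q_0(z)+q_2(z)|w|^2\big),\\
V_\pm(y)&:=\chi_0\Big(\frac s{s_0}\Big)\Big(1-\chi_0\Big(\frac{|(u,s')|}{2s}\Big)\Big)\Big(\frac{m_0+g\rho u}2\mp\frac{2fu+gu^2}{4\alpha}\Big).
\end{align*}

The function $V$ satisfies the required bounds, since $(1-\epsilon)/\delta>\kappa>1+\mu/2$. In the cone containing $\supp V_\pm$, the functions $m_0$, $g\rho u$, $fu$ and $gu^2$ are, up to logarithms, symbols of orders
$$-1+5\epsilon,\qquad-\tfrac12+\tfrac72\epsilon,\qquad5\epsilon-\delta,\qquad\tfrac12+\tfrac72\epsilon-\delta .$$
By \eqref{eps} all four are less than $-\mu$. So $V_\pm$ satisfy the required bounds too.

Let $\Gamma:=\{x=0,\ u=0,\ |s'|<s\}$. For $\hat\phi\in C_0^\infty(\Gamma)$ take $\chi\in C_0^\infty(\Gamma)$ equal to $1$ near $2\supp\hat\phi$, and put $\phi_t:=\chi(y'/t)e^{it\Delta_{y'}}\phi$. By non-stationary phase, $\phi_t-e^{it\Delta_{y'}}\phi$ and its time derivative are $O(t^{-\infty})$ in every Sobolev norm. On $\supp\phi_t$ the variable $s$ is comparable to $t$. We set
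$$\Psi(t):=\Phi(s)\phi_t+\Theta(s)\partial_s\phi_t .$$
Up to $O(t^{-\infty})$, the vector $(i\partial_t+\Delta_{y'}-K(s))\Psi$ equals
$$(\partial_s^2\Phi-K\Phi)\phi_t+(2\partial_s\Phi-K\Theta+\partial_s^2\Theta)\partial_s\phi_t+2(\partial_s\Theta)\partial_s^2\phi_t .$$
By Proposition \ref{quasi} its norm is $\lesssim t^{-1-\epsilon}$.

It remains to estimate the function $\mathcal R:=H+\Delta_{y'}-K(s)$ on $\supp\Psi$, where it is polynomially bounded. Outside the region $\{|w|\leq z,\ |x|+|u|\leq s/10\}$, the weight $\varpi$ exceeds a positive power of $s$. By \eqref{q2} this part of $\mathcal R\Psi$ is $O(t^{-\infty})$. Inside the region all the cutoff factors equal $1$. If $f,g,\rho,m_0$ were evaluated at $s$ instead of $s\pm\alpha w_1$, the sum $V_+(y+\alpha x)+V_-(y-\alpha x)$ would be exactly $m_0+g\rho u-(f+gu)z$, as in \eqref{K}. Since $|w|\leq\varpi s^{(1-\epsilon)/2}$ and $z+|u|\leq\varpi R$, the mean value theorem gives
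$$|\mathcal R|\lesssim\varpi^3s^{(1-\epsilon)/2-1}\big(s^{-1+5\epsilon}+s^{-3/2+7\epsilon/2+\delta}\big)\lesssim\varpi^3s^{-1-\epsilon},$$
where we used \eqref{eps}. Hence $\|(i\partial_t-H)\Psi(t)\|$ is integrable, and the limit
$$\Omega\hat\phi:=\lim_{t\to\infty}e^{itH}\Psi(t)=\lim_{t\to\infty}e^{itH}\chi_0(s/s_0)\Phi(s)e^{it\Delta_{y'}}\phi$$
exists.

As $\|\Phi(s)\|\to1$, the map $\Omega$ extends to an isometry on $L^2(\Gamma)$. The second expression for $\Omega$ shows that $H\Omega=\Omega|\xi|^2$. By \eqref{q2}, $x/t$ and $u/t$ tend to $0$ along $\Psi(t)$, while $y'/t$ behaves as for the free evolution. Therefore $P^+\Omega=\Omega\,2\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
In this proof $x$ denotes a point of $X$. The operator $H$ has no positive eigenvalues or thresholds \cite{FH}. So $\langle x\rangle^{-1}(H-\zeta)^{-1}\langle x\rangle^{-1}$ is bounded for nonreal $\zeta$ near $I$ \cite{PSS}. For fixed $V_0$ and small $\eta$, the resolvent identity gives the same bound for $H_\eta$, uniformly in $\eta$. By the theory of smooth operators \cite[Section XIII.7]{RS}, the wave operators $w_\pm:=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH_\eta}e^{-itH}1_I(H)$ exist, and
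\begin{equation}\label{sm}
\int_\R\|\langle x\rangle^{-1}e^{-itH_\eta}1_I(H_\eta)\phi\|^2dt\leq C\|\phi\|^2 .
\end{equation}

Let $\phi\in1_I(H)\Ran\Omega$, and write $\psi_t,\phi_t$ for the evolutions under $H$. Duhamel's formula and \eqref{sm} give $\|w_-\psi-\psi\|^2=2\re(w_-\psi-\psi,w_-\psi)=O(\eta)$ and
\begin{align*}
(w_+\phi,w_-\psi)-(\phi,\psi)&=i\eta\int_\R(V_0\phi_t,e^{-itH_\eta}w_-\psi)dt\\
&=i\eta\int_\R(V_0\phi_t,\psi_t)dt+o(\eta).
\end{align*}
In the last step the integrand converges locally uniformly, and the tails are uniformly small by \eqref{sm}. We have $w_+\phi\in\Ran1_\Gamma(P_\eta^+)$. It therefore suffices to find $\phi$ and $V_0$ for which the last integral is nonzero.

Choose $\phi$ whose spectral measure is equivalent to the Lebesgue measure on $I$. Suppose that $\int(V_0\phi_{t+t'},\psi_t)dt=0$ for all $V_0$ and $t'$. By \eqref{sm} the Fourier transforms in $t$, denoted by $\tilde\phi(\lambda,x)$ and $\tilde\psi(\lambda,x)$, are locally square integrable, and our assumption implies that their product vanishes almost everywhere. For a.e.\ $\lambda$ both are smooth solutions of $(H-\lambda)u=0$, and $\tilde\phi(\lambda,\cdot)\neq0$ for a.e.\ $\lambda\in I$. For such $\lambda$ the function $\tilde\psi(\lambda,\cdot)$ vanishes on an open set, and hence identically by unique continuation. So $\psi=0$, which is a contradiction.
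\end{proof}

\end{document}
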